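\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\alg}{_{\mathrm{alg}}}
\newcommand{\sm}{_{\mathrm{sm}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Alt}{{\textstyle\bigwedge\nolimits}}

\title{The range in which algebraic cycles are rationally smoothable}
\author{Claude}
\date{Autonomous unpublished manuscript}

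\begin{document}

\begin{abstract}
Kleiman proved that a cycle of codimension $c$ on a smooth projective complex
variety of dimension $n\leq 2c+1$ has a nonzero multiple equivalent to a
combination of smooth subvarieties. We study how far this range extends. For
$c=3$ the optimal range turns out to be $n\leq 9$, rather than $n\leq 7$: up to
dimension nine, twice any cycle is a difference of two smooth subschemes, while
a certain simple abelian tenfold carries an algebraic class that is not a
rational combination of smooth subvarieties. For every $c\geq2$ we find such a
class in dimension $8c$, so the optimal bound grows linearly with $c$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective complex variety. The subvarieties of codimension
$c$ span a subspace $H^{2c}(X,\Q)\alg$ of $H^{2c}(X,\Q)$, and the smooth ones
span a subspace $H^{2c}(X,\Q)\sm$ of that. This paper is about the following
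form of a problem of Borel and Haefliger \cite[5.17]{BH}.

\begin{question}\label{Q}
For which $n$ and $c$ does $H^{2c}(X,\Q)\sm=H^{2c}(X,\Q)\alg$ hold for every
smooth projective variety $X$ of dimension $n$?
\end{question}

With integral coefficients, the answer is positive for $n<2c$ by Koll\'ar and
Voisin \cite{KV}, who extended work of Hironaka \cite{Hir}. There are integral
counterexamples due to Hartshorne--Rees--Thomas \cite{HRT}, Debarre \cite{Deb},
Benoist--Debarre \cite{BD} and others. These rest on congruences, and say
nothing about Question~\ref{Q}.

With rational coefficients, Kleiman \cite[Theorem~5.8]{Kle} gave a positive
answer for $n\leq 2c+1$. The problem was taken up again by Benoist and Voisin
\cite{BV}, who list no further positive case and no counterexample. They show
that Hartshorne's conjecture on complete intersections would force a negative
answer for $c=2$ and large $n$, and that the symplectic analogue always has a
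positive answer.

A counterexample in dimension $n$ gives one in every larger dimension
(Lemma~\ref{Lem product}). So Question~\ref{Q} asks for the least dimension
$n(c)\leq\infty$ of a counterexample in codimension $c$, and Kleiman's theorem
reads $n(c)\geq 2c+2$. We add three things to this picture:
\begin{itemize}
\item Kleiman's bound is not optimal in general;
\item in codimension three, the exact bound can be determined;
\item in every codimension, Kleiman's bound has the right order of magnitude.
\end{itemize}

\begin{thm}\label{Thm three}
We have $n(3)=10$. More precisely:
\begin{enumerate}
\item If $X$ is smooth projective of dimension at most $9$ and $z\in\CH^3(X)$,
then $2z=[Z_1]-[Z_2]$ in $\CH^3(X)$ for smooth closed subschemes $Z_1,Z_2$ of
pure codimension $3$.
\item There is a simple abelian variety $A$ of dimension $10$ such that
$H^6(A,\Q)\alg$ has dimension $2$ and $H^6(A,\Q)\sm$ has dimension $1$.
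\end{enumerate}
\end{thm}

\begin{thm}\label{Thm linear}
For every $c\geq2$ we have $2c+2\leq n(c)\leq 8c$.
\end{thm}

The positive statement holds in the Chow group and the negative ones hold in
cohomology. Thus the same bounds apply modulo rational, algebraic or homological
equivalence. In particular, up to dimension $9$ every cycle of codimension
$c\neq2$ is rationally smoothable. We do not determine $n(c)$ exactly for
$c\neq3$.

The proof of Theorem~\ref{Thm three}(1) is short. It follows Kleiman's strategy
of passing to Chern classes and degeneracy loci, but uses alternating maps in
place of general ones. Their degeneracy loci are the Pfaffian subschemes
familiar from the study of codimension $3$ subvarieties of projective space
\cite{BE,Oko}, and their singularities only appear in codimension $10$.

For the counterexamples we work on simple abelian varieties. As in
\cite{Deb,BD}, Sommese's Barth--Lefschetz theorem shows that Chern classes of
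the normal bundle of a smooth subvariety $Z\subseteq A$ come from $A$. In place
of congruences, we prove polynomial equations between the contractions of these
classes with holomorphic vector fields. Such contractions are infinitesimal
invariants, in the sense going back to Mumford \cite{Mum}, of the family of
translates of $Z$. In codimension $3$ we let three translates collide, and find
that an exterior product of total degree $10$ vanishes
(Theorem~\ref{Thm collision}). In general we apply the Cayley--Hamilton theorem
to the Atiyah class \cite{Ati} of the normal bundle (Theorem~\ref{Thm trace}).

It remains to find algebraic classes violating these equations. For
Theorem~\ref{Thm linear} we use the Weil classes on Prym varieties, which
Schoen \cite{Sch} proved to be algebraic. These do not exist in codimension $3$
on a tenfold. There we use a half twist, in the sense of van Geemen \cite{vG},
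of the exterior square of a Deligne--Mostow Hodge structure.

\subsection*{Outline of the paper}
Section~\ref{Sec Pfaffian} proves Theorem~\ref{Thm three}(1).
Section~\ref{Sec contraction} collects the facts we need on subvarieties of
abelian varieties. The equation in codimension $3$ is established in
Section~\ref{Sec collision} and applied in Section~\ref{Sec tenfold} to prove
Theorem~\ref{Thm three}(2). Section~\ref{Sec Weil} proves
Theorem~\ref{Thm linear}; it is independent of Sections~\ref{Sec collision}
and~\ref{Sec tenfold}.

\subsection*{Notation and conventions}
All schemes are over $\C$, and varieties are irreducible. Smooth subschemes are
allowed to be empty or disconnected. Cohomology has complex coefficients unless
we specify otherwise, and a complex class is called \emph{algebraic} if it is a
$\C$-linear combination of cycle classes. Tate twists are omitted. The symbol
$\doteq$ denotes equality up to a nonzero constant depending only on the
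dimensions and degrees involved.

\numberwithin{equation}{section}

\section{Pfaffian loci and smoothing}\label{Sec Pfaffian}

In this section, $X$ is a smooth projective variety.

\begin{Lemma}\label{Lem Pfaffian}
Assume $\dim X\leq9$, and let $E$ be a globally generated vector bundle of odd
rank on $X$. Then there is a smooth closed subscheme $D(E)\subseteq X$ of pure
codimension $3$ with
\[
[D(E)]=c_1(E)c_2(E)-c_3(E)\in\CH^3(X).
\]
\end{Lemma}

\begin{proof}
An alternating form on a space of odd dimension has odd corank, and the forms of
corank $k$ make up a smooth stratum of codimension $\binom k2$. Since $\Alt^2E$
is globally generated, a general section $\phi$ is transverse to all of these
strata. It misses those with $k\geq5$, because $\binom52=10>\dim X$. Hence the
locus $D(E)$ where $\phi$ has corank at least $3$ is smooth of pure codimension
$3$. By the formula for alternating degeneracy loci of the expected codimension
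\cite{JLP,HT}, its class is the Schur polynomial
$s_{(2,1)}(E)=c_1(E)c_2(E)-c_3(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm three}(1)]
Write $z=\sum n_i[V_i]$, and choose vector bundles $E$ and $F$ with
$[E]-[F]=\sum n_i[\O_{V_i}]$ in $K_0(X)$. They have the same rank, which we make
odd by adding a trivial summand to both. Choose a line bundle $L$ such that
$E'=E\otimes L$ and $F'=F\otimes L$ are globally generated.

For a subvariety $V$ of codimension $3$, the sheaf $\O_V$ has $c_1=c_2=0$ and
$c_3=2[V]$ \cite[Example~15.3.1]{Ful}. The same holds for $\O_V\otimes L$, since
the two sheaves are isomorphic away from a closed subset of codimension $4$.
The Whitney formula now gives
\[
c_1(E')=c_1(F'),\qquad c_2(E')=c_2(F'),\qquad c_3(E')=c_3(F')+2z.
\]
By Lemma~\ref{Lem Pfaffian}, we get $2z=[D(F')]-[D(E')]$.
\end{proof}

\begin{Lemma}\label{Lem product}
If $\alpha\in H^{2c}(X,\Q)\alg$ does not lie in $H^{2c}(X,\Q)\sm$, then its
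pullback to $X\times\P^m$ does not lie in $H^{2c}(X\times\P^m,\Q)\sm$.
\end{Lemma}

\begin{proof}
By generic smoothness, a general fibre $X\times\{t\}$ is transverse to any given
finite collection of smooth subvarieties. An expression for the pullback of
$\alpha$ would therefore restrict to one for $\alpha$.
\end{proof}

\section{Normal bundles and contractions}\label{Sec contraction}

In this section, $A$ is an abelian variety of dimension $n$, and $T$ is its space
of holomorphic vector fields. We identify $H^*(A)$ with the algebra of
translation invariant forms. Contraction with $u\in T$ is an odd derivation
$\iota_u$ of $H^*(A)$, of bidegree $(-1,0)$.

If $Z\subseteq A$ is a smooth subvariety with normal bundle $N$, we write
$s_u\in H^0(Z,N)$ for the image of $u$. These sections generate $N$.

\begin{Thm}[Hartshorne, Sommese]\label{Thm BL}
Let $A$ be simple, and let $Z\subseteq A$ be a smooth subvariety of codimension
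$c$. Then $N$ is ample, and the restriction $H^j(A,\Q)\to H^j(Z,\Q)$ is
bijective for $j\leq n-2c$.
\end{Thm}

\begin{proof}
See \cite[Proposition~4.1]{Har} and \cite[Corollary~3.5 and (3.6.1)]{Som}. The
passage from homotopy groups to cohomology is spelled out in \cite[\S3]{BD}.
\end{proof}

\begin{Def}
Let $M\subseteq A$ be a compact complex submanifold of pure codimension $r$, with
normal bundle $N_M$. The \emph{Gysin map}
\[
\tau_M\colon H^q(M,\det N_M)\to H^{q+r}(A,\O_A)
\]
is the Serre dual of the restriction $H^{n-q-r}(A,K_A)\to H^{n-q-r}(M,K_A|_M)$.
\end{Def}

\begin{Lemma}\label{Lem Gysin}
The Gysin maps have the following properties.
\begin{enumerate}
\item We have $\tau_M(\sigma\cdot\gamma|_M)\doteq\tau_M(\sigma)\gamma$ for
$\gamma\in H^*(A,\O_A)$.
\item If $M_\lambda$ is a smooth proper family of submanifolds and
$\sigma_\lambda\in H^0(M_\lambda,\det N_{M_\lambda})$ depends holomorphically on
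$\lambda$, then $\tau_{M_\lambda}(\sigma_\lambda)$ is continuous in $\lambda$.
\item If $M=\bigcap M_j$ is a transverse intersection and
$\sigma_j\in H^0(M_j,\det N_{M_j})$, then
$\prod\tau_{M_j}(\sigma_j)\doteq\tau_M(\bigotimes\sigma_j|_M)$.
\item If $Z$ is smooth of codimension $3$, then
$\tau_Z(s_u\wedge s_{u'}\wedge s_{u''})\doteq\iota_u\iota_{u'}\iota_{u''}[Z]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The pairing of $\tau_M(\sigma)$ with an invariant form $\beta$ is
$\int_M\sigma\cdot\beta$. This gives (1) and (2). For (4), use
\[
\int_A\iota_u\iota_{u'}\iota_{u''}[Z]\wedge\beta
=\pm\int_Z\iota_u\iota_{u'}\iota_{u''}\beta
=\pm\int_Z(s_u\wedge s_{u'}\wedge s_{u''})\cdot\beta
\]
for $\beta$ of type $(n,n-3)$.

For (3), recall that a section $\sigma$ defines a class with supports in
$H^r_M(A,\O_A)=H^0(A,\mathcal H^r_M(\O_A))$ lifting $\tau_M(\sigma)$. If
$f_1,\dots,f_r$ are local equations for $M$, this class is the generalised
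fraction with numerator $\sigma(df_1\wedge\dots\wedge df_r)$ and denominators
$f_1,\dots,f_r$. Cup product multiplies the numerators and concatenates the
denominators, so (3) holds locally with supports in $M$, hence globally.
\end{proof}

\section{Colliding translates}\label{Sec collision}

In this section, $A$ is an arbitrary abelian variety and $Z\subseteq A$ is a
smooth subvariety of codimension $3$. For $u_1,u_2,v\in T$ we set
\[
\theta(v)=\iota_{u_1}\iota_{u_2}\iota_v[Z]\in H^3(A,\O_A).
\]
Let $M_0\subseteq Z$ be the zero scheme of $(s_{u_1},s_{u_2})$. By Bertini's
theorem, $M_0$ is smooth of pure codimension $9$ in $A$ when $(u_1,u_2)$ is
general.

\begin{Lemma}\label{Lem collision}
Assume that $M_0$ is smooth of pure codimension $9$ in $A$. Then there is a map of
line bundles $\beta\colon\det N|_{M_0}\to\det N_{M_0}$ such that for all
$v_0,v_1,v_2\in T$,
\[
\theta(v_0)\theta(v_1)\theta(v_2)
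=\tau_{M_0}\big(\beta(s_{v_0}\wedge s_{v_1}\wedge s_{v_2})\big).
\]
\end{Lemma}

\begin{proof}
Let $\Delta$ be a small disc with coordinate $\lambda$, and put $u_0=0$. If
$f=(f_1,f_2,f_3)$ are local equations for $Z$, consider the nine equations
\begin{equation}\label{Eq divided}
f(x)=0,\qquad \frac{f(x+\lambda u_1)-f(x)}{\lambda}=0,\qquad
\frac{f(x+\lambda u_2)-f(x)}{\lambda}=0.
\end{equation}
The ideal they generate does not depend on $f$, so they define a closed analytic
subspace $\mathcal M\subseteq A\times\Delta$. Its fibre over $0$ is $M_0$, and its
fibre over $\lambda\neq0$ is $M_\lambda=\bigcap_{j=0}^2(Z-\lambda u_j)$. After
shrinking $\Delta$, the map $\mathcal M\to\Delta$ is smooth and proper, and these
intersections are transverse.

Let $\phi_j\colon\mathcal M\to Z$ be the map $(x,\lambda)\mapsto x+\lambda u_j$,
and let $\mathcal N$ be the normal bundle of $\mathcal M$. In the frames given by
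$f$ and by \eqref{Eq divided}, the natural map
$\rho\colon\mathcal N\to\bigoplus_j\phi_j^*N$ is block triangular, with diagonal
blocks $I_3$, $\lambda I_3$, $\lambda I_3$. Hence $\det\rho=\lambda^6\nu$ for an
isomorphism
\[
\nu\colon\det\mathcal N\to\textstyle\bigotimes_j\phi_j^*\det N.
\]
For $i\in\{1,2\}$, the section $\phi_j^*s_{u_i}$ vanishes on $M_0$. It therefore
equals $\lambda P_{ji}$ for some $P_{ji}\in H^0(\mathcal M,\phi_j^*N)$. Define
\[
\sigma=\nu^{-1}\Big(\textstyle\bigotimes_j
P_{j1}\wedge P_{j2}\wedge\phi_j^*s_{v_j}\Big)\in H^0(\mathcal M,\det\mathcal N).
\]
The powers of $\lambda$ match, so that
$(\det\rho)(\sigma)=\bigotimes_j\phi_j^*(s_{u_1}\wedge s_{u_2}\wedge s_{v_j})$.
Translations act trivially on cohomology, so Lemma~\ref{Lem Gysin}(3,4) gives
\[
\theta(v_0)\theta(v_1)\theta(v_2)\doteq\tau_{M_\lambda}(\sigma|_{M_\lambda})
\]
for $\lambda\neq0$. By Lemma~\ref{Lem Gysin}(2), this also holds for $\lambda=0$.

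On $M_0$ all three maps $\phi_j$ are the inclusion into $Z$. Thus
$\sigma|_{M_0}$ is the value on $(s_{v_0},s_{v_1},s_{v_2})$ of a trilinear bundle
map $N^{\otimes3}|_{M_0}\to\det N_{M_0}$ that does not depend on the $v_j$. The
product $\theta(v_0)\theta(v_1)\theta(v_2)$ is alternating in the $v_j$, because
each factor has odd degree. We may therefore replace the trilinear map by its
antisymmetrisation, which factors through $\det N|_{M_0}$.
\end{proof}

\begin{Thm}\label{Thm collision}
Assume that $c_1(N)=\ell|_Z$ for some $\ell\in H^{1,1}(A)$. Then for all
$u_1,u_2,v_0,v_1,v_2\in T$,
\begin{equation}\label{Eq collision}
\iota_{u_1}\ell\cdot\theta(v_0)\theta(v_1)\theta(v_2)=0\in H^{10}(A,\O_A).
\end{equation}
\end{Thm}

\begin{proof}
The left hand side is polynomial in $(u_1,u_2)$, so we may assume that
Lemma~\ref{Lem collision} applies. Set
$D=s_{v_0}\wedge s_{v_1}\wedge s_{v_2}\in H^0(Z,\det N)$. If $\nabla$ is a Chern
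connection on $\det N$ with curvature $\Theta$, then
$\bar\partial(\nabla D)=\Theta D$. Hence
\[
D\cdot\ell|_Z=0\in H^1(Z,\det N\otimes\Omega^1_Z).
\]
Along $M_0$ the field $u_1$ is tangent to $Z$, so it defines a map
$\Omega^1_Z|_{M_0}\to\O_{M_0}$. Restricting and applying this map, we find
\[
D\cdot(\iota_{u_1}\ell)|_{M_0}=0\in H^1(M_0,\det N|_{M_0}).
\]
Now apply $\tau_{M_0}\circ\beta$ and use Lemma~\ref{Lem Gysin}(1).
\end{proof}

\begin{Rmk}
Equation \eqref{Eq collision} is empty when $\dim A\leq9$, in agreement with
Theorem~\ref{Thm three}(1). It can be checked directly when $Z$ is an intersection
of divisors with classes $x_1,x_2,x_3$. Indeed, all four factors then lie in the
ideal generated by the three odd elements $\iota_{u_1}x_i$.
\end{Rmk}

\section{A simple abelian tenfold}\label{Sec tenfold}

To apply Theorem~\ref{Thm collision} we need a simple abelian tenfold with an
algebraic class of codimension $3$ that is not a polynomial in divisors. We
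first construct its Hodge structure, and then show that the construction is
induced by algebraic cycles.

Let $f$ be a very general polynomial of degree $6$. Consider the smooth
projective curves
\[
C\colon y^4=f(x),\qquad E\colon r^4=t^2-1,
\]
with the automorphisms $\sigma(y)=iy$ and $\tau(r)=ir$. The curve $E$ has genus
$1$, and $e=dt/r^3$ spans $H^{1,0}(E)$ and satisfies $\tau^*e=ie$. Let
$V\subseteq H^1(C)$ be the $(-i)$-eigenspace of $\sigma^*$. Then $V^{1,0}$ is
spanned by $dx/y$, and $\bar V^{1,0}$ by the forms $x^kdx/y^3$ with $0\leq k\leq3$.
So $V$ has a basis $b_0,\dots,b_4$ with $b_0$ of type $(1,0)$ and the others of
type $(0,1)$. The intersection form identifies $\bar V$ with $V^*$. In the dual
basis $b^0,\dots,b^4$, the vector $b^0$ has type $(0,1)$ and the others have type
$(1,0)$.

\begin{Def}
Let $P=C\times C\times E$, and let $G$ be the group of order $32$ generated by
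$(\sigma,1,\tau)$, $(1,\sigma,\tau)$ and the exchange of the first two factors.
Define
\[
H=\big(H^1(C,\Q)\otimes H^1(C,\Q)\otimes H^1(E,\Q)\big)^G\subseteq H^3(P,\Q),
\]
and let $\pi$ be the projector onto $H$ obtained by composing the K\"unneth
projector with the average over $G$. It is given by an algebraic cycle.
\end{Def}

The exchange acts with a Koszul sign, so
\begin{equation}\label{Eq H}
H_\C=\big(\Alt^2V\otimes e\big)\oplus\big(\Alt^2V^*\otimes\bar e\big).
\end{equation}
Thus $H$ has dimension $20$, and Hodge types $(2,1)$ and $(1,2)$ only.

\begin{Lemma}\label{Lem correspondence}
There are an abelian variety $A$ of dimension $10$ and an algebraic
correspondence $\phi\colon H^3(P,\Q)\to H^1(A,\Q)$ restricting to an isomorphism
on $H$.
\end{Lemma}

\begin{proof}
We first show that $P/G$ is uniruled. Its function field is generated by
$s_1=x_1+x_2$, $s_2=x_1x_2$, $z=y_1y_2/r$ and $u=z^2t$. These satisfy
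$u^2=z^4+f(x_1)f(x_2)$, and $f(x_1)f(x_2)$ is a polynomial of degree $6$ in
$s_1,s_2$. If $F$ is its homogenisation, then $P/G$ is birational to the
hypersurface
\[
\big\{u^2=z^4+s_0^2F(s_0,s_1,s_2)\big\}\subseteq\P(1,1,1,2,4)
\]
of degree $8$. Its affine cone is nonsingular away from $\{u=z=s_0F=0\}$, which
has codimension $2$, so the hypersurface is normal. By adjunction its canonical
sheaf is $\O(-1)$. A general complete intersection curve avoids the singular
locus and has negative canonical degree, so the hypersurface is uniruled by the
Miyaoka--Mori criterion \cite{MM}.

Let $Q$ be a resolution of $P/G$. Since $Q$ is a uniruled threefold, $\CH_0(Q)$
is supported on a divisor. By Bloch--Srinivas \cite{BS}, a nonzero multiple of
the diagonal is then equivalent to a cycle supported on
$(D\times Q)\cup(Q\times D')$ for divisors $D,D'$. So $H^3(Q,\Q)$ is spanned by
the images of $H^1(\tilde D,\Q)$ and $H^3(\tilde D',\Q)$ under algebraic
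correspondences, where the tildes denote resolutions. By hard Lefschetz,
$H^3(\tilde D',\Q)$ is in turn the image of $H^1(\tilde D',\Q)$.

The graph of $P\dashrightarrow Q$ induces a map $H^3(Q,\Q)\to H^3(P,\Q)$ whose
image contains $H^3(P,\Q)^G$. Composing with $\pi$ and passing to Albanese
varieties, we get an abelian variety $B$ and an algebraic surjection
$H^1(B,\Q)\to H$. By Poincar\'e reducibility, we can make this an isomorphism by
replacing $B$ with a quotient. The intersection form of $P$ is nondegenerate on
$H$, so the transposed correspondence maps $H$ isomorphically onto
$H^{19}(B,\Q)$. Finally, the Poincar\'e bundle gives an algebraic isomorphism
from $H^{19}(B,\Q)$ to $H^1(A,\Q)$, where $A$ is the dual of $B$.
\end{proof}

\begin{Def}
Let $\xi$ and $\eta$ be the alternating $5\times5$ matrices with entries
\[
\xi_{jk}=\phi\pi(b^j\otimes b^k\otimes\bar e),\qquad
\eta_{jk}=\phi\pi(b_j\otimes b_k\otimes e)
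\]
in $H^1(A)$. Their entries with $j<k$ form a basis of $H^1(A)$. Define
\[
h=\tr(\xi\eta)\in H^2(A),\qquad w=\tr\big((\xi\eta)^3\big)\in H^6(A).
\]
\end{Def}

\begin{Lemma}\label{Lem Hodge ring}
The abelian variety $A$ is simple, and $h$ and $w$ are algebraic. The Hodge
classes of degree $2$ span the line $\C h$, and those of degree $6$ span a space
of dimension at most $2$.
\end{Lemma}

\begin{proof}
The tensor $\sum b_j\otimes b^j\in H^2(C\times C)$ is a linear combination of the
graphs of the powers of $\sigma$, and similarly $e\otimes\bar e\in H^2(E\times E)$
is algebraic. Up to sign, the class
\[
\sum_{j_1,\dots,j_6}(b^{j_1}\otimes b^{j_2}\otimes\bar e)\otimes
(b_{j_2}\otimes b_{j_3}\otimes e)\otimes\dots\otimes
(b_{j_6}\otimes b_{j_1}\otimes e)\in H^{18}(P^6)
\]
is a product of pullbacks of these two classes. Applying $(\phi\pi)^{\otimes6}$
and restricting to the diagonal of $A^6$ gives $\pm w$. So $w$ is algebraic, and
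the same argument works for $h$.

As $f$ varies, $V$ is the Deligne--Mostow local system with six weights $\frac14$
and one weight $\frac12$. These weights satisfy their integrality condition, so
the monodromy group is a lattice in $\operatorname{PU}(1,4)$ \cite{DM}. By Borel
density, the Zariski closure of any finite index subgroup of the linear
monodromy group contains $\SL(V)$. Since $f$ is very general, a Hodge class in a
tensor power of $H$ is fixed by such a subgroup \cite[Proposition~7.5]{Del}, and
hence by $\SL(V)$.

The summands in \eqref{Eq H} are non-isomorphic irreducible representations of
$\SL(V)$, and complex conjugation exchanges them. So $H$ is an irreducible Hodge
structure and $A$ is simple.

Considering the centre $\mu_5$ shows that for $k\in\{1,3\}$, all invariants in
$\Alt^{2k}H_\C$ lie in
\[
\Alt^k\big(\Alt^2V\big)\otimes\Alt^k\big(\Alt^2V^*\big)
=\End\Big(\Alt^k\big(\Alt^2V\big)\Big).
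\]
Now $\Alt^2V$ is irreducible, and
$\Alt^3(\Alt^2V)=S_{(3,1,1,1)}V\oplus S_{(2,2,2)}V$. The spaces of invariants
therefore have dimensions $1$ and $2$ respectively.
\end{proof}

\begin{Lemma}\label{Lem computation}
There exist $u_1,u_2,v_0,v_1,v_2\in T$ such that
$\iota_{u_1}h\cdot\prod_{j=0}^2\iota_{u_1}\iota_{u_2}\iota_{v_j}w\neq0$.
\end{Lemma}

\begin{proof}
Separate the index $0$ from the indices $1,\dots,4$ by writing
\[
\xi=\begin{pmatrix}0&p^t\\-p&X\end{pmatrix},\qquad
\eta=\begin{pmatrix}0&q^t\\-q&Y\end{pmatrix},\qquad
\xi\eta=\begin{pmatrix}-p^tq&p^tY\\-Xq&XY-pq^t\end{pmatrix}.
\]
The entries of $X$ and $q$ give a basis of $H^{1,0}(A)$, and those of $Y$ and $p$
give a basis of $H^{0,1}(A)$. All of them anticommute. Reversing the order of the
factors gives $p^tYXq=q^tXYp$ and $p^tYXYXq=-q^tXYXYp$. Expanding the trace, we
find that the parts of $w$ of degree $1$ and $2$ in $q$ are
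\begin{equation}\label{Eq w}
w_1=6\,q^tXYXYp,\qquad w_2=3(p^tYp)(q^tXq)-6(q^tp)(q^tXYp).
\end{equation}

An element of $T$ is specified by the values it gives to $(X,q)$. Let
$e_1,\dots,e_4$ be the standard basis, and put $E_{jk}=e_je_k^t-e_ke_j^t$ and
$J=E_{12}+E_{34}$. We choose
\[
u_1=(J,0),\quad u_2=(0,e_1),\quad v_0=(0,e_2),\quad v_1=(E_{13},0),\quad
v_2=(E_{14},0).
\]
Then $\iota_{u_1}h=-2(Y_{12}+Y_{34})$. It suffices to show that the product of the
other three factors is nonzero modulo this element, so from now on we set
\[
g=Y_{12}=-Y_{34},\qquad a=Y_{13},\quad b=Y_{14},\quad c=Y_{23},\quad d=Y_{24}.
\]

Substitute $(X,q)=\eps_1u_1+\eps_2u_2+\eps_3v_j$ in $w$, with odd parameters
$\eps_i$, and write the result as $6\eps_1\eps_2\eps_3\theta_j$. Up to sign,
$6\theta_j$ is the contraction $\iota_{u_1}\iota_{u_2}\iota_{v_j}w$. Only $w_2$
contributes to $\theta_0$, and only $w_1$ contributes to $\theta_1$ and
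$\theta_2$. The vector $m=Yp$ has entries
\begin{align*}
m_1&=gp_2+ap_3+bp_4,& m_2&=-gp_1+cp_3+dp_4,\\
m_3&=-ap_1-cp_2-gp_4,& m_4&=-bp_1-dp_2+gp_3,
\end{align*}
and \eqref{Eq w} gives
\begin{align*}
\theta_0&=2p_1m_1+2p_2m_2+p_3m_3+p_4m_4\\
&=-\big(4g\,p_1p_2-2g\,p_3p_4+3a\,p_1p_3+3b\,p_1p_4+3c\,p_2p_3+3d\,p_2p_4\big),\\
\theta_1&=e_1^t(JYE_{13}-E_{13}YJ)m=-2gm_3+am_2-2cm_1\\
&=3ga\,p_1+4gc\,p_2+3ac\,p_3+(ad+2bc)\,p_4,\\
\theta_2&=e_1^t(JYE_{14}-E_{14}YJ)m=-2gm_4+bm_2-2dm_1\\
&=3gb\,p_1+4gd\,p_2+(bc+2ad)\,p_3+3bd\,p_4.
\end{align*}
Multiplying out, we get
\[
\theta_1\theta_2=12\,gabc\,p_1p_3+12\,gabd\,p_1p_4-20\,gacd\,p_2p_3
-20\,gbcd\,p_2p_4-14\,abcd\,p_3p_4,
\]
and finally
\[
\theta_0\theta_1\theta_2=(36+36+60+60+56)\,gabcd\,p_1p_2p_3p_4\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm three}(2)]
Take the vectors of Lemma~\ref{Lem computation}, and for $\alpha\in H^6(A)$ put
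\[
R(\alpha)=\iota_{u_1}h\cdot\prod_{j=0}^2\iota_{u_1}\iota_{u_2}\iota_{v_j}\alpha.
\]
Each class $\iota_{u_1}\iota_{u_2}\iota_{v_j}h^3$ is divisible by $\iota_{u_1}h$,
whose square is zero. Hence
\begin{equation}\label{Eq R}
R(\lambda h^3+\mu w)=\mu^3R(w),\qquad R(w)\neq0.
\end{equation}
In particular $h^3$ and $w$ are linearly independent. By
Lemma~\ref{Lem Hodge ring}, they form a basis of $H^6(A,\Q)\alg\otimes\C$.

Let $Z\subseteq A$ be a smooth subvariety of codimension $3$. By
Theorem~\ref{Thm BL}, we have $c_1(N)=\ell|_Z$ for a Hodge class $\ell$, and
$\ell\neq0$ because $N$ is ample. So $\ell$ is a nonzero multiple of $h$, and
Theorem~\ref{Thm collision} gives $R([Z])=0$. By \eqref{Eq R}, this means that
$[Z]\in\C h^3$. Conversely, this line contains the classes of smooth complete
intersections.
\end{proof}

\section{Trace identities and Weil classes}\label{Sec Weil}

In this section, $c\geq2$ is arbitrary. The equation we prove needs more room
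than that of Section~\ref{Sec collision}, because we first cut $Z$ down to a
locus along which two vector fields are tangent to it.

Let $A$ be a simple abelian variety of dimension $n\geq8c-3$, and let
$Z\subseteq A$ be a smooth subvariety of codimension $c$. By
Theorem~\ref{Thm BL}, there are unique Hodge classes $\gamma_j\in H^{2j}(A,\Q)$
for $0\leq j\leq c$ with $\gamma_j|_Z=c_j(N)$. The self-intersection formula gives
$\gamma_c=[Z]$. Let $\pi_k$ be the $k$-th power sum in $c$ variables, expressed in
the elementary symmetric functions and evaluated at $\gamma_1,\dots,\gamma_c$.

\begin{Lemma}\label{Lem tangency}
For general $u_1,u_2\in T$, there is a smooth closed subscheme $Y\subseteq Z$
such that:
\begin{enumerate}
\item $u_1$ and $u_2$ are tangent to $Z$ along $Y$;
\item the inclusion extends to a map $Y\times\Spec\C[t]/(t^3)\to Z$ whose
derivative in $t$ at $t=0$ is $u_1$;
\item $H^j(A)\to H^j(Y)$ is injective for $j\leq4c-3$.
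\end{enumerate}
\end{Lemma}

\begin{proof}
Let $Y_1\subseteq Z$ be the zero locus of $s_{u_1}$. If $f$ is a local system of
equations for $Z$, then the coefficient of $t^2$ in $f(z+tu_1)$ defines a global
section $s'$ of $N|_{Y_1}$. For general $u_3\in T$, let $Y_2\subseteq Y_1$ be the
zero locus of $s'+s_{u_3}$. Finally, let $Y\subseteq Y_2$ be the zero locus of
$s_{u_2}$. Since the $s_u$ generate $N$, each of these loci is smooth of
codimension $c$ in the previous one. Statement (1) is clear, and the map in (2)
is $(z,t)\mapsto z+tu_1+t^2u_3$.

For the zero locus of a section of an ample vector bundle, Sommese's Lefschetz
theorem says that restriction of cohomology is injective in degrees up to the
expected dimension \cite[Theorem~7.1.1]{Laz}. Applying it three times, we see that
$H^j(Z)\to H^j(Y)$ is injective for $j\leq n-4c$. Together with
Theorem~\ref{Thm BL}, this proves (3).
\end{proof}

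\begin{Thm}\label{Thm trace}
For all $u_1,u_2\in T$, we have
\begin{equation}\label{Eq trace}
\sum_{j=1}^c\frac{(-1)^j}{(2c-j)(2c-j-1)}\;
\iota_{u_1}\gamma_j\cdot\iota_{u_1}\iota_{u_2}\pi_{2c-j}=0\in H^{4c-3}(A).
\end{equation}
\end{Thm}

\begin{proof}
We may assume that $u_1,u_2$ are general, and it suffices to prove the equation
after restriction to the subscheme $Y$ of Lemma~\ref{Lem tangency}. Let
$\eps_1,\eps_2$ be odd parameters. The map
\[
\omega\mapsto\omega|_Y+\eps_1\omega(u_1)+\eps_2\omega(u_2)
\]
on $\Omega^1_Z|_Y$ induces a ring homomorphism from $H^*(Z,\Omega_Z^*)$ to
$\Alt[\eps_1,\eps_2]\otimes H^*(Y,\Omega_Y^*)$. For $\gamma\in H^*(A)$, it sends
$\gamma|_Z$ to the restriction of
\begin{equation}\label{Eq exp}
\gamma+\eps_1\iota_{u_1}\gamma+\eps_2\iota_{u_2}\gamma
-\eps_1\eps_2\iota_{u_1}\iota_{u_2}\gamma.
\end{equation}
The same map with coefficients in $\End N$ sends the Atiyah class of $N$ to
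\[
\Theta=a+\eps_1b_1+\eps_2b_2.
\]
Here $a$ is the Atiyah class of $N|_Y$, and $b_i\in H^1(Y,\End N|_Y)$ is the
Kodaira--Spencer class of the first order deformation of $N|_Y$ in the direction
$u_i$. We normalise Atiyah classes so that their characteristic coefficients are
the Chern classes.

By naturality of the Atiyah class, $a$ commutes with $b_1$ and $b_2$. By
Lemma~\ref{Lem tangency}(2), the deformation $b_1$ extends to second order, so its
obstruction vanishes:
\[
b_1^2=0\in H^2(Y,\End N|_Y).
\]
A Dolbeault representative of $\Theta$ is locally a $c\times c$ matrix over a
commutative ring, so it satisfies the Cayley--Hamilton equation. The
characteristic coefficients are given by \eqref{Eq exp} with $\gamma=\gamma_j$.
Taking the coefficient of $\eps_1$, we get
\[
\sum_{j=0}^{c-1}(-1)^j(c-j)\,\gamma_j\,a^{c-j-1}b_1
+\sum_{j=1}^c(-1)^j\,\iota_{u_1}\gamma_j\cdot a^{c-j}=0.
\]
Multiply on the right by $b_1b_2a^{c-2}$. This kills the first sum, and taking
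traces leaves
\[
\sum_{j=1}^c(-1)^j\,\iota_{u_1}\gamma_j\cdot\tr\big(a^{2c-j-2}b_1b_2\big)=0.
\]
On the other hand, $\tr\Theta^k$ is given by \eqref{Eq exp} with $\gamma=\pi_k$.
Its coefficient of $\eps_1\eps_2$ shows that
$(\iota_{u_1}\iota_{u_2}\pi_k)|_Y=k(k-1)\tr(a^{k-2}b_1b_2)$, which finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm linear}]
The lower bound is Kleiman's theorem. For the upper bound, let $\tilde C\to C$ be
a connected \'etale cyclic cover of degree $16$ of a very general curve of genus
$c+1$. Let $A$ be the factor of the Jacobian of $\tilde C$ with
\[
H^1(A)=\bigoplus_\chi V_\chi,
\]
where $\chi$ runs over the eight faithful characters of the deck group and
$V_\chi$ is the corresponding eigenspace. By Riemann--Roch,
$\dim V_\chi^{1,0}=\dim V_\chi^{0,1}=c$, so $\dim A=8c$. Let $e_\chi$ be a
generator of $\Alt^{2c}V_\chi$. We use two known results.
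\begin{itemize}
\item The space $\bigoplus_\chi\C e_\chi$ of Weil classes is defined over $\Q$ and
consists of algebraic classes \cite{Sch}; see also \cite[Theorem~1.2]{PZ}.
\item Since $c+1\geq3$, the monodromy group is arithmetic in the unitary group of
the $\Q(\zeta_{16})$-vector space $H^1(A,\Q)$ \cite[Theorem~2.4]{Loo}.
\end{itemize}
As in Lemma~\ref{Lem Hodge ring}, the second result implies that all Hodge
tensors are fixed by $\prod_{\{\chi,\bar\chi\}}\SL(V_\chi)$, where
$V_{\bar\chi}=V_\chi^*$. The $V_\chi$ are pairwise non-isomorphic irreducible
representations of this group, and $\operatorname{Aut}(\C)$ permutes them
transitively. Hence $A$ is simple.

Let $S$ be the torus of tuples $(t_\chi)$ with $t_{\bar\chi}=t_\chi^{-1}$, acting
on $V_\chi$ by $t_\chi$. Its $2c$-torsion is the centre of $\prod\SL(V_\chi)$, so
it fixes every Hodge class. If a monomial with $k_\chi$ factors from each $V_\chi$
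occurs in a Hodge class, we must therefore have
$k_\chi\equiv k_{\bar\chi}\pmod{2c}$ for all $\chi$. For a smooth subvariety $Z$ of
codimension $c$, it follows that $\gamma_1,\dots,\gamma_{c-1}$ are fixed by $S$,
and that
\[
[Z]=\gamma_c=\gamma+\sum_\chi\lambda_\chi e_\chi
\]
with $\gamma$ fixed by $S$. We claim that all $\lambda_\chi$ vanish.

The action of $S$ preserves the Hodge decomposition, so $S$ also acts on $T$,
compatibly with contraction. Since \eqref{Eq trace} holds for all $u_1,u_2$, it
remains true when $\gamma_c$ is replaced by
$\gamma+\sum t_\chi^{2c}\lambda_\chi e_\chi$ for any $t\in S$.

Choose $\chi$ and $\psi$ with $\psi\neq\chi,\bar\chi$, and consider the
coefficient of $t_\chi^{2c}t_\psi^{2c}$ in the resulting equation. The terms with
$j<c$ are at most linear in $\gamma_c$, because $2c-j<2c$, so they do not
contribute. Since $\pi_c=(-1)^{c-1}c\,\gamma_c$ modulo the lower classes, the term
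with $j=c$ gives
\[
\lambda_\chi\lambda_\psi\big(\iota_{u_1}e_\chi\cdot\iota_{u_1}\iota_{u_2}e_\psi
+\iota_{u_1}e_\psi\cdot\iota_{u_1}\iota_{u_2}e_\chi\big)=0.
\]
The two summands have different degrees in $V_\chi$. Both are nonzero for general
$u_1,u_2$, because $c\geq2$. Hence $\lambda_\chi\lambda_\psi=0$. But $[Z]$ is
rational and $\operatorname{Aut}(\C)$ permutes the lines $\C e_\chi$ transitively,
so if one $\lambda_\chi$ vanishes then they all do. This proves the claim.

Thus $H^{2c}(A,\Q)\sm$ is fixed pointwise by $S$. A nonzero rational Weil class is
algebraic and is not fixed by $S$, so $n(c)\leq8c$.
\end{proof}

\end{document}
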